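\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\jx}{\langle\xi\rangle}

\begin{document}
\title[The lifespan of the Prandtl expansion]{The lifespan of the Prandtl expansion: breakdown of arbitrarily weak boundary layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how long Prandtl's expansion describes a weak boundary layer of the Navier--Stokes equations in the half-plane with the no-slip condition. For a tangentially analytic layer of size $\eps$, the expansion holds up to time $\exp(c/\eps)$. This time scale is optimal. For arbitrarily small entire data, the Prandtl solution blows up by time $\exp(C/\eps)$, and the Navier--Stokes solutions cease to have a boundary layer expansion with any regular profile. In particular, smallness and analyticity do not give global solutions of the Prandtl equation. The same mechanism makes the expansion fail in finite time for concentrated rough vortex pairs that descend towards the wall. The failure occurs at the attachment point between the vortices. The proofs are based on the first moment of the layer, which is scale invariant and obeys a Burgers equation in logarithmic time.
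\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the small viscosity limit of the Navier--Stokes equations in $\R^2_+$,
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tU^\nu-\nu\Delta U^\nu+U^\nu\cdot\nabla U^\nu+\nabla p^\nu=0,\qquad \operatorname{div}U^\nu=0,\\
&U^\nu|_{y=0}=0,\qquad U^\nu|_{t=0}=U_0^\nu.
\end{aligned}\right.
\end{equation}
Throughout, $U^\nu=(u^\nu,v^\nu)$ is the unique solution of finite energy.

A vortex that passes near a wall and moves away leaves a thin layer of moving fluid behind. Our question is whether such a layer, if it is weak enough, simply diffuses, so that boundary layer theory describes it for all time.

In the absence of walls, $U^\nu$ converges to the Euler solution $U^e=(u^e,v^e)$ on every finite time interval, even for merely bounded vorticity; see \cite{CDE}. Near a wall one expects Prandtl's expansion
\begin{equation}\label{ansatz}
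u^\nu=u^e(t,x,y)+u^p(t,x,y/\sqrt\nu)+O(\sqrt\nu),\qquad v^\nu=v^e(t,x,y)+O(\sqrt\nu).
\end{equation}
Let $V(t,x)=u^e(t,x,0)$ and $Y=y/\sqrt\nu$. The profile $u=V+u^p$ should solve
\begin{equation}\label{Pr}
\left\{\begin{aligned}
&\pa_tu+\pa_x(u^2)+\pa_Y(uv)-\pa_Y^2u=\pa_tV+V\pa_xV,\qquad v=-\int_0^Y\pa_xu\,dY',\\
&u|_{Y=0}=0,\qquad \lim_{Y\to\infty}u=V.
\end{aligned}\right.
\end{equation}
Sammartino and Caflisch \cite{SC} justified \eqref{ansatz} for analytic data, and Maekawa \cite{Mae} did so for vorticity supported away from the wall; see also \cite{WWZ,KVW2}. Motivated by the ground effect, Huang, Wang, Yue and Zhang \cite{HWYZ} proved the inviscid limit for rough vortex patches away from the wall. Wang, Yue and Zhang \cite{WYZ} then treated point vortices. All of these results hold on a short time interval.

Strong layers are known to break down. After the computations of van Dommelen and Shen \cite{VDS}, blow-up for \eqref{Pr} was proved by E and Engquist \cite{EE} when $V=0$, and by Kukavica, Vicol and Wang \cite{KVW1} for $V$ proportional to $\sin x$. Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM} described the singularity. The data in these works are large. They can be made small in $L^\infty$ by the scaling
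\begin{equation}\label{scaling}
u(t,x,Y)\mapsto\lambda^2u(\lambda^2t,x,\lambda Y),
\end{equation}
but only by making the layer correspondingly thick.

For weak layers, the known results point towards global regularity. For analytic data of size $\eps$ and fixed thickness, P.~Zhang and Z.~Zhang \cite{ZZ} obtained a lifespan of at least $\eps^{-4/3}$. Ignatova and Vicol \cite{IV} improved this to $\exp(\eps^{-1}/\log\eps^{-1})$. Global existence is stated in \cite{PZ,WWZ2} under an additional zero-flux condition, which we discuss below. We show that weak layers do break down, and we find the time scale.

\subsection{Main results}

We use an undemanding notion of expansion, so that our negative results exclude more than \eqref{ansatz}. The functions $V$ and $\pa_xV$ are always assumed continuous.

\begin{definition}\label{def}
A \emph{regular layer} on $[0,T]$ is a function $u$ on $[0,T]\times[-\ell,\ell]\times[0,\infty)$, for some $\ell>0$, with the following properties: $u$ and $\pa_xu$ are bounded, and continuous outside $\{t=Y=0\}$; $u(t,x,0)=0$ for $t>0$; and $u\to V$ pointwise as $Y\to\infty$. Its \emph{datum} is $u|_{t=0}$. It is a \emph{regular solution} if it satisfies \eqref{Pr} in distributions.

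We say that \emph{the Prandtl expansion holds on $[0,T]$}, for a given $V$ and a given datum, if there are a regular layer $u$ and a sequence $\nu\to0$ such that, for every $R>0$,
\begin{equation}\label{E}
\big\|U^\nu-\big(u(t,x,y/\sqrt\nu),0\big)\big\|_{L^2((0,T)\times(-\ell,\ell)\times(0,R\sqrt\nu))}=o(\nu^{1/2}).
\end{equation}
\end{definition}

The profile in \eqref{E} is not assumed to solve an equation. The ansatz \eqref{ansatz} gives \eqref{E} with the better error $O(\nu^{3/4})$.

Let $H=L^2(\R_+,e^{Y^2/4}dY)$ and $H_1=\{f\in H: f'\in H,\ f(0)=0\}$, with $\|f\|_{H_1}=\|f'\|_H$. We call a real function $u_0(x,Y)$ an \emph{analytic datum} if, for some $\rho>0$,
\begin{equation}\label{analytic}
\int_\R e^{10\rho|\xi|}\,\|\hat u_0(\xi)\|_{H_1}^2\,d\xi<\infty.
\end{equation}
Here the hat denotes the Fourier transform in $x$. We write $\mathbb P$ for the Leray projection in $\R^2_+$.

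\begin{theorem}\label{thm:main}
Let $u_0$ be an analytic datum, and let $U_0^\nu=\mathbb P(\eps u_0(x,y/\sqrt\nu),0)$. Let $T_\eps$ be the supremum of the times $T$ for which the Prandtl expansion holds on $[0,T]$ with $V=0$ and datum $\eps u_0$.

\textup{(1)} There is $c>0$ such that $T_\eps\ge e^{c/\eps}$ for all small $\eps>0$. More precisely, \eqref{Pr} has a solution $u$ on $[0,e^{c/\eps}]$, analytic in $x\in\R$, and for all $\nu<\nu_0(\eps)$,
\[
\sup_{0\le t\le e^{c/\eps}}\big\|U^\nu(t)-\big(u(t,x,y/\sqrt\nu),0\big)\big\|_{L^2(\R^2_+)}\le C_\eps\sqrt\nu .
\]

\textup{(2)} Assume that $u_0(0,\cdot)=0$ and that
\begin{equation}\label{mu}
\mu:=-\int_0^\infty Y\,\pa_xu_0(0,Y)\,dY
\end{equation}
is positive. Then $T_\eps<\infty$ for every $\eps>0$, and
\[
\limsup_{\eps\to0}\ \eps\log T_\eps\le\frac{2\pi}{3\mu}.
\]

Both bounds also hold for the lifespan of regular solutions of \eqref{Pr} with $V=0$ and datum $\eps u_0$.
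\end{theorem}

For example, both parts apply to $u_0=-xe^{-x^2}Ye^{-Y^2/4}$. The blow-up itself needs neither analyticity nor any condition on the size of the datum.

\begin{theorem}\label{thm:any}
Let $V=0$. Suppose that $u_0(0,\cdot)=0$, that $Y\pa_xu_0(0,Y)$ is integrable and not identically zero, and that $\mu\ge0$. Then no function is a regular solution of \eqref{Pr} with datum $u_0$ on $[0,T]$ for every $T$.
\end{theorem}

Our third result concerns data of the type considered in \cite{HWYZ}, which do not depend on $\nu$. The configuration is the usual model of the wake of an aircraft near the ground.

\begin{theorem}\label{thm:pair}
Let $\Gamma,x_0,y_0,K>0$. There are $T_*,r_0>0$ with the following property. Let $\omega_0$ be odd in $x$. Suppose that its restriction to $\{x>0\}$ has integral $\Gamma$, is supported in the disc of radius $r\le r_0$ about $(x_0,y_0)$, and satisfies $0\le\omega_0\le Kr^{-2}$. Let $U^\nu$ and $U^e$ start from the velocity given by the Biot--Savart law of $\R^2_+$. Then the Prandtl expansion with $V=u^e|_{y=0}$ and datum $V(0,x)$ does not hold on $[0,T_*]$.
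\end{theorem}

Some comments are in order.

\begin{itemize}
\item Theorem \ref{thm:main} shows that ``almost global'' in \cite{IV} cannot be improved to ``global''. For $V=0$, it also removes the logarithm from the lifespan and justifies the Prandtl approximation on that time scale. Note that the layer itself has $L^2$ norm of order $\nu^{1/4}$. We know of no earlier blow-up result for small data.

\item The global results in \cite{PZ,WWZ2} assume $\int_0^\infty u_0\,dY=0$. As we understand them, their proofs use $\int_0^\infty u\,dY=0$ at all times. For \eqref{Pr} with $V=0$, however,
\[
\pa_t\int_0^\infty u\,dY=-\pa_Yu|_{Y=0}-\pa_x\int_0^\infty u^2\,dY,
\]
so this constraint is not propagated. Imposing it only at $t=0$ does not give global existence. Indeed, $u_0=xe^{-x^2}(Y-Y^3/4)e^{-Y^2/4}$ has zero flux and $\mu=\sqrt\pi$.

\item In Theorem \ref{thm:pair} the number $\ell$ is arbitrary, so the expansion fails at $x=0$, whatever happens beneath the vortices. This is an attachment point of the outer flow at all times, since $\pa_xV(t,0)>0$. The mechanism is that the outer flow dies down as the vortices move apart, and the retarded fluid then flows back towards the centre.

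\item The condition $u_0(0,\cdot)=0$ is needed only to obtain an actual singularity. Proposition \ref{prop:burgers} shows that the small-data bounds fail on the same time scale for every analytic datum with $\int_0^\infty Yu_0\,dY\not\equiv0$.

\item Several questions are left open. Our constant $c$ does not match $2\pi/(3\mu)$. We do not show that the expansion persists up to the singular time. Nor do we decide whether, for the vortex pair, $U^\nu\to U^e$ in $L^2$ after the breakdown.
\end{itemize}

\subsection{Outline of the proof}

The moment $\int_0^\infty Yu\,dY$ is conserved by the Dirichlet heat flow and is invariant under \eqref{scaling}. A weak layer therefore decays like $\eps/t$, and the nonlinear terms accumulate like $\eps\log t$.

To see their sign, let $V=0$ and restrict the equation to $x=0$, as in \cite{EE}. The function $a=-\pa_xu|_{x=0}$ and its primitive $A=\int_0^Ya$ satisfy $\pa_ta=\pa_Y^2a+2a^2-\pa_Y(aA)$. For decaying solutions, this gives
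\[
\frac{d}{dt}\int_0^\infty Ya\,dY=2\int_0^\infty Ya^2\,dY+\frac12\Big(\int_0^\infty a\,dY\Big)^2 .
\]
Thus the nonlocal term has a favourable sign. Moreover, $2$ is the critical Fujita exponent of the half-line; see \cite{Lev}. We localize the identity and obtain the following criterion, in which the solution may change sign.

\begin{theorem}\label{thm:fujita}
Let $b$ be bounded on $[0,T]\times[0,\infty)$ and continuous outside the origin. Put $B=\int_0^zb$, $b_0=b|_{t=0}$ and $h=b|_{z=0}$. Assume that $h\ge0$ and that
\begin{equation}\label{eqb}
\pa_tb-\pa_z^2b=g(t)\big(2b^2-\pa_z(bB)\big)
\end{equation}
in distributions, where $g\ge g_0>0$ is continuous. Suppose that, for some $0<R_0\le\sqrt T$,
\begin{equation}\label{defm}
m:=\int_0^{R_0}zb_0\,dz-\int_{R_0}^\infty z|b_0|\,dz+\int_0^{R_0^2/2}\Big(h+\frac{g_0}4\int_0^{R_0}zb^2\,dz\Big)dt>0 .
\end{equation}
Then $T\le R_0^2\exp\big(C_0/(g_0m)\big)$, where $C_0$ is an absolute constant.
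\end{theorem}

We prove this criterion in Section 2. In Section 3 we show that any profile in \eqref{E} produces a solution of \eqref{eqb}, and deduce Theorems \ref{thm:any} and \ref{thm:pair}. Section 4 studies small solutions of \eqref{Pr} in self-similar variables and proves part (2) of Theorem \ref{thm:main}. Section 5 proves part (1). The point there is that the Navier--Stokes error loses analyticity only at the rate $C\eps/(1+t)$.

\section{Fujita type criterion}

In this section we prove Theorem \ref{thm:fujita}. Weights with an algebraic tail, combined with Hardy's inequality, were used for \eqref{Pr} in \cite{KVW1}. The summation over scales adapts the test function method for critical exponents \cite{Zh,IS}.

Fix $0\le\varpi\in C_c^\infty(1,2)$ with integral one, and set
\[
\chi_R(z)=\int\varpi(r)\min\big(z,(rR)^3z^{-2}\big)\,dr .
\]
Then $\chi_R(z)=R\chi_1(z/R)$ is smooth and nondecreasing in $R$. It equals $z$ for $z\le R$, and is a multiple of $z^{-2}$ for $z\ge2R$. Moreover,
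\begin{equation}\label{chi}
\min(z,R^3z^{-2})\le\chi_R\le\min(z,8R^3z^{-2}),\qquad |\chi_R''|\le CR^{-2}\chi_R\mathbf 1_{z\ge R}.
\end{equation}

\begin{lemma}\label{lem:coercive}
For every $b\in L^\infty(\R_+)$, with $B=\int_0^zb$,
\[
Q_R(b):=\int_0^\infty\big(2\chi_Rb^2+\chi_R'\,bB\big)\,dz\ge\frac12\int_0^\infty\chi_Rb^2\,dz .
\]
\end{lemma}

\begin{proof}
The inequality is linear in the weight and invariant under scaling. So it suffices to prove it for $\chi=\min(z,z^{-2})$. Since $bB=(B^2)'/2$ and $|B|\le Cz$, integration by parts gives
\begin{align*}
\int_0^\infty\chi'bB\,dz&=\frac32B(1)^2-3\int_1^\infty z^{-4}B^2\,dz,\\
\int_1^\infty z^{-2}\Big(b-\frac Bz\Big)^2dz&=\int_1^\infty z^{-2}b^2\,dz+B(1)^2-2\int_1^\infty z^{-4}B^2\,dz .
\end{align*}
Therefore
\[
\int_0^\infty(2\chi b^2+\chi'bB)\,dz=2\int_0^1zb^2\,dz+\frac12\int_1^\infty z^{-2}b^2\,dz+\frac32\int_1^\infty z^{-2}\Big(b-\frac Bz\Big)^2dz.\qedhere
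\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fujita}]
Let $\theta$ be smooth and nonincreasing, with $\theta=1$ on $[0,\frac12]$, $\theta=0$ on $[1,\infty)$, and $|\theta'|^2\le C\theta$. For $R_0\le R\le\sqrt T$, put $\Theta_R=\theta(t/R^2)\chi_R(z)$. Testing \eqref{eqb} with $\Theta_R$ gives
\begin{equation}\label{weak}
\int\chi_Rb_0\,dz+\int\theta(t/R^2)\big(h+gQ_R(b)\big)\,dt=-\iint b\,(\pa_t+\pa_z^2)\Theta_R\,dz\,dt .
\end{equation}
To justify this, multiply $\Theta_R$ by cut-offs. The cut-off at $z=\infty$ is harmless because $\chi_R=O(z^{-2})$ and $|bB|\le Cz$. Near $z=0$, use $\zeta(z/\eta)$, where $\zeta=0$ near $0$ and $\zeta=1$ on $[1,\infty)$. The functions $(z\zeta(z/\eta))''$ are bounded in $L^1$, are supported in $[0,\eta]$, and have integral one. They produce the term $h$ as $\eta\to0$. The initial term follows by bounded convergence.

Set
\[
S_R=\{R^2/2\le t\le R^2\}\cup\{z\ge R\},\qquad I(R)=\iint\Theta_Rb^2,\qquad J(R)=\iint_{S_R}\Theta_Rb^2 .
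\]
By \eqref{chi} and the Cauchy--Schwarz inequality, the right side of \eqref{weak} is at most
\[
CR^{-2}\Big(R^2\int\chi_R\,dz\Big)^{1/2}J(R)^{1/2}=C_1J(R)^{1/2}.
\]
By Lemma \ref{lem:coercive}, the quadratic term on the left is at least $g_0I(R)/2$. We spend half of it on the last term of \eqref{defm}. Since $h\ge0$, $0\le\chi_R\le z$, and $\chi_R=z$ on $[0,R_0]$, we obtain
\begin{equation}\label{IJ}
m+\frac{g_0}4I(R)\le C_1J(R)^{1/2}.
\end{equation}

Let $R_n=2^nR_0$, and let $N$ be the largest integer with $R_N^2\le T$. The intervals $[R_k^2/2,R_k^2]$ are disjoint, $\Theta_R$ is nondecreasing in $R$, and
\[
\sum_{k\le n,\ R_k\le z}\chi_{R_k}(z)\le10\min(z,R_n)^3z^{-2}\le10\chi_{R_n}(z).
\]
Hence $\sum_{k\le n}J(R_k)\le11\,I(R_n)$. Define
\[
y_{-1}=m,\qquad y_n=m+\frac{g_0}{44}\sum_{k=0}^nJ(R_k).
\]
By \eqref{IJ}, $y_n\le C_1J(R_n)^{1/2}$ for $0\le n\le N$. As $y_n\ge y_{n-1}>0$, it follows that
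\[
\frac1{y_{n-1}}-\frac1{y_n}=\frac{g_0J(R_n)}{44\,y_ny_{n-1}}\ge\frac{g_0}{44C_1^2}.
\]
Summation gives $N+1\le44C_1^2/(g_0m)$. Since $T<4^{N+1}R_0^2$, the theorem follows.
\end{proof}

\section{Breakdown of the expansion}

\subsection{Passage to the limit}

\begin{lemma}\label{lem:limit}
A regular layer that satisfies \eqref{E} is a regular solution of \eqref{Pr}.
\end{lemma}

\begin{proof}
Put $\delta=\sqrt\nu$, and write $\tilde u=u^\nu$ and $\tilde v=v^\nu/\delta$ in the variables $(t,x,Y)$. Then
\begin{align*}
\pa_t\tilde u+\pa_x(\tilde u^2)+\pa_Y(\tilde u\tilde v)-\pa_Y^2\tilde u-\nu\pa_x^2\tilde u&=-\pa_xp^\nu,\\
\nu\big(\pa_t\tilde v+\pa_x(\tilde u\tilde v)+\pa_Y(\tilde v^2)-\pa_Y^2\tilde v-\nu\pa_x^2\tilde v\big)&=-\pa_Yp^\nu .
\end{align*}
By \eqref{E}, $\tilde u-u=o(\delta^{1/2})$ and $\tilde v=o(\delta^{-1/2})$ in $L^2$ on each set $\{Y<R\}$. Hence $\pa_Yp^\nu\to0$ in distributions, and $(\tilde u-u)\tilde v\to0$ in $L^1_{\rm loc}$. With $\Psi^\nu=\int_0^Y\tilde u$, we also have
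\[
u\tilde v=-\pa_x(u\Psi^\nu)+\Psi^\nu\pa_xu\longrightarrow uv
\]
in distributions. Thus $P=\pa_tu+\pa_x(u^2)+\pa_Y(uv)-\pa_Y^2u$ is independent of $Y$.

Test $P$ with $\zeta(t,x)R^{-1}\varpi(Y/R)$ and let $R\to\infty$. For $1<Y<2$, the function $u(t,x,RY)$ converges boundedly to $V$. The function $R^{-1}v(t,x,RY)$ is bounded and converges weakly-$*$ to $-Y\pa_xV$. We obtain $P=\pa_tV+\pa_x(V^2)-V\pa_xV$, which is \eqref{Pr}.
\end{proof}

\subsection{The equation on the stagnation line}

Suppose that $V(t,0)=0$ for all $t$. Define
\[
\kappa(t)=\pa_xV(t,0),\qquad\Lambda(t)=\exp\int_0^t\kappa,\qquad\tau(t)=\int_0^t\Lambda^2 .
\]

\begin{lemma}\label{lem:axis}
Let $u$ be a regular solution whose datum vanishes on $x=0$, and let $a=-\pa_xu|_{x=0}$. Then
\[
b\big(\tau(t),\Lambda(t)Y\big)=\Lambda(t)^2\big(a(t,Y)+\kappa(t)\big)
\]
defines a solution of \eqref{eqb} on $[0,\tau(T)]$, with $g=\Lambda^{-4}$ and $h=\Lambda^2\kappa$.
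\end{lemma}

\begin{proof}
Write \eqref{Pr} as
\begin{equation}\label{fixedx}
(\pa_t-\pa_Y^2)(u-V)+2u\pa_xu-V\pa_xV+\pa_Y(uv)=0 .
\end{equation}
The $x$-derivatives here are continuous functions. So \eqref{fixedx} holds for each fixed $x$, in distributions in $(t,Y)$. At $x=0$ it is a homogeneous linear equation for $u(t,0,Y)$. Lemma \ref{lem:unique} gives $u(t,0,Y)=0$.

Now divide \eqref{fixedx} by $x$ and let $x\to0$. By bounded convergence, with $A=\int_0^Ya$,
\[
(\pa_t-\pa_Y^2)(a+\kappa)=2a^2-\kappa^2-\pa_Y(aA).
\]
In terms of $f=a+\kappa$ and $F=\int_0^Yf$, this reads
\[
\pa_tf-\kappa Y\pa_Yf+2\kappa f=\pa_Y^2f+2f^2-\pa_Y(fF),\qquad f|_{Y=0}=\kappa .
\]
Substitute $f=\Lambda^{-2}b$ and $F=\Lambda^{-3}B$. The left side becomes $\pa_\tau b$, and the right side becomes $\pa_z^2b+\Lambda^{-4}(2b^2-\pa_z(bB))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:any}}

Suppose that $u$ is a global regular solution. By Lemma \ref{lem:axis}, $b=a$ solves \eqref{eqb} with $g=1$ and $h=0$. As $R_0\to\infty$, the sum of the first two terms of \eqref{defm} tends to $\mu\ge0$. The last term is nondecreasing in $R_0$, and it is eventually positive because $a\not\equiv0$. Thus $m>0$ for some $R_0$. Theorem \ref{thm:fujita} now gives a contradiction for large $T$. \qed

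\subsection{Proof of Theorem \ref{thm:pair}}

The next proposition applies to any outer flow that stretches the wall at the origin by a finite total amount.

\begin{proposition}\label{prop:outer}
Suppose that $V(t,0)=0$, $\kappa\ge0$ and $\Lambda(1)>1$. If \eqref{Pr} has a regular solution on $[0,T]$, $T\ge1$, with datum $V(0,x)$, then
\[
T\le2\Lambda(1)^2\exp\Big(\frac{4C_0\Lambda(T)^4}{\Lambda(1)^4-1}\Big).
\]
\end{proposition}

\begin{proof}
In Lemma \ref{lem:axis} we have $b_0=0$, $h\ge0$ and $g\ge\Lambda(T)^{-4}$. Take $R_0^2=2\tau(1)\le2\Lambda(1)^2$, and note that $T\le\tau(T)$. If $\tau(T)<R_0^2$, there is nothing to prove. Otherwise apply Theorem \ref{thm:fujita} on $[0,\tau(T)]$, with
\[
m\ge\int_0^{\tau(1)}h\,d\tau=\int_0^1\Lambda^4\kappa\,dt=\frac{\Lambda(1)^4-1}4.\qedhere
\]
\end{proof}

For the vortex pair, $V$ is odd in $x$. Let $s_1>0$ be the constant in Proposition \ref{prop:euler}, and fix
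\[
T_*>2e^{18}\exp\big(4C_0e^{36}/(e^{2s_1}-1)\big).
\]
For $r_0$ small, that proposition gives $\kappa\ge0$ and $e^{s_1/2}\le\Lambda(1)\le\Lambda(T_*)\le e^9$. By Proposition \ref{prop:outer} there is no regular solution on $[0,T_*]$. By Lemma \ref{lem:limit} the expansion does not hold there. \qed

\section{Estimates for the Prandtl equation}

\subsection{Functional spaces}

From now on $V=0$. We use self-similar variables, as in \cite{GW}:
\[
u(t,x,Y)=\frac1{1+t}\,w(s,x,z),\qquad s=\log(1+t),\qquad z=\frac Y{\sqrt{1+t}} .
\]
Equation \eqref{Pr} becomes the autonomous equation
\begin{equation}\label{eqw}
\pa_sw=\mathcal Lw+N(w,w),\qquad w|_{s=0}=\eps u_0,
\end{equation}
where
\[
\mathcal L=\pa_z^2+\frac z2\pa_z+1,\qquad N(w_1,w_2)=-w_1\pa_xw_2+\pa_zw_1\int_0^z\pa_xw_2 .
\]
Solutions are understood through Duhamel's formula.

With the Dirichlet condition, $\mathcal L$ is self-adjoint on $H$, and $\langle(1-\mathcal L)f,f\rangle_H=\|f\|_{H_1}^2$. The odd Hermite functions $\pa_z^{2n+1}e^{-z^2/4}$, $n\ge0$, form an orthogonal basis of eigenfunctions, with eigenvalues $-n$. The orthogonal projection onto the kernel is
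\[
f\mapsto\Big(\int_0^\infty zf\,dz\Big)\varphi,\qquad \varphi(z)=\frac{z}{2\sqrt\pi}e^{-z^2/4}.
\]
We denote the complementary part of $f$ by $f^\perp$. The semigroup $e^{s\mathcal L}$ is a contraction on $H$ and on $H_1$, and
\begin{gather}
\|e^{s\mathcal L}f\|_{H_1}\le C(1+s^{-1/2})\|f\|_H,\label{sg1}\\
\|e^{s\mathcal L}f^\perp\|_{H_1}\le e^{-s}\min\big(\|f\|_{H_1},\ C(1+s^{-1/2})\|f\|_H\big).\label{sg2}
\end{gather}
We also have $\|f\|_H\le\|f\|_{H_1}$, $\|f\|_{L^1}\le C\|f\|_H$ and $\|f\|_{L^\infty}\le C\|f\|_{H_1}$. Hence
\begin{equation}\label{bil}
\Big\|f_1f_2-f_1'\int_0^zf_2\Big\|_H\le C\|f_1\|_{H_1}\|f_2\|_H .
\end{equation}
Finally, $\int z\varphi^2=1/(2\pi)$ and $\int\varphi=1/\sqrt\pi$, so
\begin{equation}\label{const}
\int_0^\infty z\Big(\varphi^2-\varphi'\int_0^z\varphi\Big)dz=2\int_0^\infty z\varphi^2\,dz+\frac12\Big(\int_0^\infty\varphi\,dz\Big)^2=\frac3{2\pi}.
\end{equation}

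\subsection{Existence for exponentially long times}

Write $\jx=1+|\xi|$.

\begin{proposition}\label{prop:exist}
Let $u_0$ satisfy \eqref{analytic}. There is $c_1>0$ such that, for small $\eps$, \eqref{eqw} has a solution on $[0,c_1/\eps]$. For every $j\ge0$,
\begin{equation}\label{wbound}
\Big\|\jx^je^{2\rho\jx}\sup_{s\le c_1/\eps}\|\hat w(s,\xi)\|_{H_1}\Big\|_{L^1_\xi\cap L^2_\xi}\le C_j\eps,
\end{equation}
and $\jx^je^{2\rho\jx}\pa_s\hat w\in L^2_{s,\xi}(H)$. The corresponding $u$ is a regular solution of \eqref{Pr}.
\end{proposition}

\begin{proof}
We use a Cauchy--Kowalevski argument with a decreasing radius. Let $0<\lambda\le1$. Let $X$ be the Banach space of functions $w$ for which $\hat w(\cdot,\xi)\in C([0,\rho/\lambda];H_1)$ for a.e.\ $\xi$ and
\[
\|w\|_X=\Big\|\sup_{s\le\rho/\lambda}e^{(4\rho-\lambda s)\jx}\big(\jx\|\hat w(s,\xi)\|_H+\|\hat w(s,\xi)\|_{H_1}\big)\Big\|_{L^1_\xi\cap L^2_\xi}<\infty .
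\]
By \eqref{analytic}, $\|e^{s\mathcal L}\eps u_0\|_X\le A_0\eps$, with $A_0$ independent of $\lambda$. The exponential weight is submultiplicative, so \eqref{bil} and Young's inequality give
\begin{equation}\label{Nbound}
\Big\|\sup_se^{(4\rho-\lambda s)\jx}\|\widehat{N(w_1,w_2)}(s,\xi)\|_H\Big\|_{L^1_\xi\cap L^2_\xi}\le C\|w_1\|_X\|w_2\|_X .
\end{equation}
Moreover,
\[
\int_0^\infty e^{-\lambda\jx s}\big(\jx+1+s^{-1/2}\big)\,ds\le\frac C\lambda .
\]
Together with \eqref{sg1}, this yields
\[
\Big\|\int_0^se^{(s-s')\mathcal L}N(w_1,w_2)(s')\,ds'\Big\|_X\le\frac{C_2}\lambda\|w_1\|_X\|w_2\|_X .
\]
Choose $\lambda=8C_2A_0\eps$. The Duhamel map is then a contraction on the ball of radius $2A_0\eps$ in $X$. This gives a solution, with $c_1=\rho/(8C_2A_0)$.

The radius $4\rho-\lambda s$ is at least $3\rho$, which proves \eqref{wbound}. For each $\xi$, testing \eqref{eqw} with $\pa_s\hat w$ gives
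\[
\|\pa_s\hat w\|_{L^2_sH}^2\le\eps^2\|\hat u_0\|_{H_1}^2+\|\widehat{N(w,w)}\|^2_{L^2_sH}.
\]
So the claim about $\pa_s\hat w$ follows from \eqref{Nbound}. Continuity and decay of $u$ and $\pa_xu$ follow from \eqref{wbound} by dominated convergence.
\end{proof}

\subsection{The Burgers equation in logarithmic time}

Let $m_0(x)=\int_0^\infty Yu_0\,dY$, and assume $m_0\not\equiv0$. Since $m_0$ tends to zero at infinity, the classical solution of
\[
\pa_\sigma\bar m+\frac3{2\pi}\bar m\,\pa_x\bar m=0,\qquad\bar m|_{\sigma=0}=m_0,
\]
has unbounded gradient as $\sigma$ tends to
\[
\sigma_*=\frac{2\pi}{3\max(-m_0')}<\infty .
\]
The next result needs no symmetry. It is reminiscent of the John--H\"ormander description of the lifespan of small quasilinear waves in three dimensions \cite{Hor}.

\begin{proposition}\label{prop:burgers}
Let $\sigma_1,K>0$. Suppose that, for a sequence $\eps\to0$, \eqref{eqw} has solutions on $[0,\sigma_1/\eps]$ such that $w$, $\pa_xw$ and $\pa_x^2w$ are continuous in $(s,x)$ with values in $H_1$, and have norm at most $K\eps$. Then $\sigma_1<\sigma_*$, and
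\[
\sup_x\big\|\eps^{-1}w(s,x)-\bar m(\eps s,x)\varphi\big\|_{H_1}\le C(\eps+e^{-s}),\qquad 0\le s\le\sigma_1/\eps .
\]
By Proposition \ref{prop:exist}, the hypothesis holds with $\sigma_1=c_1$ and some $K$.
\end{proposition}

\begin{proof}
By \eqref{bil}, $\|\pa_x^jN(w,w)\|_H\le C\eps^2$ for $j\le1$. Duhamel's formula and \eqref{sg2} give
\[
\|\pa_x^jw^\perp(s,x)\|_{H_1}\le C(\eps e^{-s}+\eps^2),\qquad j\le1 .
\]
Write $w=\eps m^\eps(\eps s,x)\varphi+w^\perp$. We project \eqref{eqw} onto $\varphi$ and use \eqref{bil} and \eqref{const}:
\[
\pa_\sigma m^\eps+\frac3{2\pi}m^\eps\pa_xm^\eps=O(e^{-\sigma/\eps}+\eps),\qquad m^\eps|_{\sigma=0}=m_0 .
\]
The error has integral $O(\eps)$ in $\sigma$. Let $\sigma'\le\sigma_1$ and $\sigma'<\sigma_*$. Gronwall's lemma along the characteristics of $m^\eps$ gives $|m^\eps-\bar m|\le C_{\sigma'}\eps$ on $[0,\sigma']\times\R$. Since $|\pa_xm^\eps|\le CK$, it follows that $|\pa_x\bar m(\sigma',\cdot)|\le CK$ for all such $\sigma'$. This forces $\sigma_1<\sigma_*$. The estimate follows by taking $\sigma'=\sigma_1$.
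\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2)}

By Lemma \ref{lem:limit}, it suffices to bound $T$ when $u$ is a regular solution on $[0,T]$ with datum $\eps u_0$. Let $a=-\pa_xu|_{x=0}$ and $a_0=-\pa_xu_0(0,\cdot)\in H_1$. By Lemma \ref{lem:axis}, $a$ solves \eqref{eqb} with $g=1$ and $h=0$.

For $R_0$ large, depending only on $a_0$, the first two terms of \eqref{defm} add up to at least $\eps\mu/2$. Hence
\[
T\le R_0^2\exp\big(2C_0/(\eps\mu)\big)\qquad\text{for every }\eps>0 .
\]
It remains to identify the constant. Put $\sigma_0=2\pi/(3\mu)$ and fix $0<\sigma<\sigma_0$.

\smallskip
\underline{Step 1: growth of the moment.}
By \eqref{sg1} and \eqref{bil}, the problem
\[
\pa_s\alpha=\mathcal L\alpha+\alpha^2-\pa_z\alpha\int_0^z\alpha,\qquad\alpha|_{s=0}=\eps a_0,
\]
has a solution that is continuous in $H_1$. It can be continued as long as its $H_1$ norm stays bounded. Write $\alpha=M(s)\varphi+\alpha^\perp$, and set
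\[
K=1+\|a_0\|_{H_1}+\frac{\mu\|\varphi\|_{H_1}}{1-\sigma/\sigma_0}.
\]
As long as $s\le\sigma/\eps$ and $\|\alpha\|_{H_1}\le2K\eps$, the bounds \eqref{sg2}--\eqref{const} give
\[
\|\alpha^\perp\|_{H_1}\le\eps\|a_0\|_{H_1}e^{-s}+C\eps^2,\qquad M'=\frac3{2\pi}M^2+O(\eps^2e^{-s}+\eps^3),
\]
with constants depending on $K$. Since $M(0)=\eps\mu$, Gronwall's lemma yields
\begin{equation}\label{Mgrowth}
M(s)=\frac{\eps\mu}{1-\eps s/\sigma_0}+O(\eps^2).
\end{equation}
Thus $\|\alpha\|_{H_1}\le K\eps$ for small $\eps$. By continuity, $\alpha$ exists and obeys these estimates on all of $[0,\sigma/\eps]$.

\smallskip
\underline{Step 2: identification with $a$.}
Let $1+t_0=e^{\sigma/\eps}$. We may assume $T>t_0$. The function $\tilde a=(1+t)^{-1}\alpha(s,z)$ solves the same problem as $a$ on $[0,t_0]$. The difference $f=a-\tilde a$ and its primitive $F$ satisfy
\[
\pa_tf+\pa_Y(Af)-\pa_Y^2f=(2a+\tilde a)f-F\pa_Y\tilde a .
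\]
In the notation of Lemma \ref{lem:unique}, $|F|\le(1+Y)^{3/2}\|f\|_*$. Also $(1+Y)^{1/2}\pa_Y\tilde a$ is bounded in $L^2_Y$. That lemma gives $a=\tilde a$ on $[0,t_0]$.

\smallskip
\underline{Step 3: the remaining time.}
The function
\[
b(t,z)=(1+t_0)\,a\big(t_0+(1+t_0)t,\sqrt{1+t_0}\,z\big)
\]
solves \eqref{eqb} with $g=1$ and $h=0$ up to time $(T-t_0)/(1+t_0)$. Its datum is $M\varphi+O(\eps^2)$ in $H$, where $M=M(\sigma/\eps)$. Now choose an absolute $R_0$ with $\int_{R_0}^\infty z\varphi\le1/8$. For small $\eps$, the first two terms of \eqref{defm} add up to at least $M/2$. Theorem \ref{thm:fujita} gives
\[
\log(1+T)\le\frac\sigma\eps+\log(1+R_0^2)+\frac{2C_0}M .
\]
By \eqref{Mgrowth},
\[
\limsup_{\eps\to0}\eps\log T_\eps\le\sigma+\frac{2C_0}\mu\Big(1-\frac\sigma{\sigma_0}\Big).
\]
We conclude by letting $\sigma\to\sigma_0$. \qed

\section{Estimates for the Navier--Stokes equations}

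In this section we prove Theorem \ref{thm:main}(1). Let $u$ be the solution in Proposition \ref{prop:exist}, and let $\log(1+T)\le c_1/\eps$. Put $\delta=\sqrt\nu\le1$ and $Y=y/\delta$. Constants denoted by $C_\eps$ may depend on $\eps$, but not on $\nu$. The other constants depend on neither.

For a radius $0\le\varrho(t)\le\rho$, chosen below, define
\[
\|f\|_k=\Big\|\jx^ke^{\varrho(t)\jx}\|\hat f(\xi)\|_{L^2_y}\Big\|_{L^2_\xi}.
\]
Let $(\cdot,\cdot)_k$ be the associated inner product, and let $\|f\|_{k,\infty}$ be the same norm with $L^\infty_y$ in place of $L^2_y$. Young's inequality gives
\begin{equation}\label{prod}
\|f_1f_2\|_k\le C\|f_1\|_{k,\infty}\|f_2\|_k,\qquad k>\tfrac12 .
\end{equation}

\subsection{The approximate solution}

We add to the layer its displacement flow, together with a corrector for the slip which that flow creates. Set
\[
\psi=-\int_Y^\infty u\,dY',\qquad d=\int_0^\infty u\,dY,\qquad\beta(Y)=Ye^{-Y},
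\]
\[
U^a=(\pa_y,-\pa_x)\Big(\delta\psi+\delta e^{-y|D_x|}d+\delta^2\beta(Y)|D_x|d\Big).
\]
The stream function and its $y$-derivative vanish at $y=0$. Hence $U^a$ is divergence free and satisfies the no-slip condition. We have $U^a=ue_1+\delta Z$, where $Z=Z^o+Z^b$ and
\[
Z^o=(\pa_y,-\pa_x)e^{-y|D_x|}d,\qquad Z^b=\big(\beta'|D_x|d,\ -\pa_x\psi-\delta\beta\,\pa_x|D_x|d\big).
\]
The field $Z^o$ is the gradient of a harmonic function, and $Z^b$ decays exponentially in $Y$. By \eqref{wbound},
\begin{equation}\label{Z}
\|Z\|_2+\|Z\|_{2,\infty}+\delta\|\nabla Z\|_{2,\infty}+\delta^{-1/2}\|Z^b\|_2\le C_\eps .
\end{equation}

\begin{lemma}\label{lem:res}
Up to a gradient, $\pa_tU^a-\nu\Delta U^a+U^a\cdot\nabla U^a=\mathcal F$, where
\[
\|U^a(0)-U_0^\nu\|_2^2+\int_0^T\|\mathcal F\|_2^2\,dt\le C_\eps\delta^3 .
\]
\end{lemma}

\begin{proof}
Since $\mathbb PU^a=U^a$ and $\mathbb PZ^o=0$, we have $U^a(0)-U_0^\nu=\delta\,\mathbb PZ^b(0)$. This is controlled by \eqref{Z}, because $\mathbb P$ commutes with Fourier multipliers in $x$.

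The terms that contain only $Z^o$ form a gradient. Using \eqref{Pr}, we find that the other terms are
\begin{align*}
\mathcal F={}&\big(\delta Z_1\pa_xu+(Z_2-v)\pa_Yu-\nu\pa_x^2u\big)e_1+\delta(\pa_t-\pa_Y^2-\nu\pa_x^2)Z^b\\
&+\delta\big(U_1^a\pa_x+Z_2\pa_Y\big)Z^b+\delta\big(ue_1+\delta Z^b\big)\cdot\nabla Z^o .
\end{align*}
Since $v=-\pa_x(\psi+d)$,
\[
Z_2-v=(1-e^{-y|D_x|})\pa_xd-\delta\beta\,\pa_x|D_x|d,\qquad\text{so}\qquad|\hat Z_2-\hat v|\le2\delta Y\xi^2|\hat d| .
\]
Next,
\[
(\pa_t-\pa_Y^2)\psi=\int_Y^\infty(u\pa_xu+v\pa_Yu)\,dY' .
\]
The derivative $\pa_td$ is controlled in $L^2_t$ by the statement on $\pa_s\hat w$ in Proposition \ref{prop:exist}. Thus each term of $\mathcal F$ is $\delta$ times a function that is bounded in $L^2_tL^2_Y$, with the required weight in $\xi$, by \eqref{wbound}. Passing from $L^2_Y$ to $L^2_y$ gains a factor $\delta^{1/2}$.
\end{proof}

\subsection{Energy estimates}

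The error $r=U^\nu-U^a$ is divergence free, vanishes at $y=0$, and solves
\begin{equation}\label{eqr}
\pa_tr-\nu\Delta r+\nabla q=-G-\delta(Z\cdot\nabla r+r\cdot\nabla Z)-r\cdot\nabla r-\mathcal F,
\end{equation}
where $G=u\pa_xr+(r_1\pa_xu+r_2\pa_yu)e_1$.

\smallskip
\underline{The linear terms.}
Since $\pa_yr_2=-\pa_xr_1$, we have $|\hat r_2(\xi,y)|\le y^{1/2}|\xi|\,\|\hat r_1(\xi)\|_{L^2_y}$. Hence $\|y^{-1/2}r_2\|_{3/2,\infty}\le\|r\|_{5/2}$. The integral $\int y|\pa_yf|^2dy$ is invariant under dilation of $y$, so \eqref{wbound} gives
\[
\|u\|_{5/2,\infty}+\|y^{1/2}\pa_yu\|_{3/2}\le\frac{C\eps}{1+t}.
\]
By \eqref{prod},
\[
|(G,r)_2|\le\|G\|_{3/2}\|r\|_{5/2}\le\frac{C_3\eps}{1+t}\|r\|_{5/2}^2,
\]
where $C_3$ does not depend on the choice of $\varrho\in[0,\rho]$. We now fix
\[
\varrho(t)=\rho-3C_3\eps\log(1+t),\qquad\log(1+T)=\frac1\eps\min\Big(c_1,\frac\rho{3C_3}\Big).
\]
Then $T\ge e^{c/\eps}$ for some $c>0$ and all small $\eps$. The remaining linear terms cost no analyticity. Indeed, by \eqref{Z},
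\[
\delta\,|(Z\cdot\nabla r+r\cdot\nabla Z,r)_2|\le\frac\nu4\|\nabla r\|_2^2+C_\eps\|r\|_2^2 .
\]

\smallskip
\underline{The nonlinear term.}
We apply $\|f\|_{L^\infty_y}^2\le2\|f\|_{L^2_y}\|\pa_yf\|_{L^2_y}$ at each frequency. With the divergence condition and the Cauchy--Schwarz inequality, this gives
\[
\|r_2\|_{2,\infty}\le C\|r\|_{5/2},\qquad\|r_1\|_{3/2,\infty}^2+\|\pa_xr\|_{3/2}^2\le C\|r\|_2\|\nabla r\|_2 .
\]
Therefore
\begin{align*}
|(r\cdot\nabla r,r)_2|&\le\|r_1\pa_xr\|_{3/2}\|r\|_{5/2}+\|r_2\pa_yr\|_2\|r\|_2\\
&\le C\|r\|_2\|\nabla r\|_2\|r\|_{5/2}\le\frac\nu4\|\nabla r\|_2^2+\frac C\nu\|r\|_2^2\|r\|_{5/2}^2 .
\end{align*}

\subsection{Proof of Theorem \ref{thm:main}(1)}

Take the inner product $(\cdot,\cdot)_2$ of \eqref{eqr} with $r$. The pressure drops out, because the weight depends only on $t$ and $\xi$. The estimates above give
\[
\frac12\frac d{dt}\|r\|_2^2+\Big(\frac{2C_3\eps}{1+t}-\frac C\nu\|r\|_2^2\Big)\|r\|_{5/2}^2+\frac\nu2\|\nabla r\|_2^2\le C_\eps\|r\|_2^2+\|\mathcal F\|_2^2 .
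\]
If $\nu<\nu_0(\eps)$, the bracket is positive as long as $t\le T$ and $\|r\|_2^2\le\nu^{5/4}$. Gronwall's lemma and Lemma \ref{lem:res} then give
\begin{equation}\label{rbound}
\|r(t)\|_2^2+\nu\int_0^t\|\nabla r\|_2^2\,dt'\le C_\eps\nu^{3/2}.
\end{equation}
For small $\nu$ this improves the assumed bound, so \eqref{rbound} holds on $[0,T]$.

To justify the computation, first project the right side of \eqref{eqr} and the initial value onto $\{|\xi|\le n\}$. The truncated problem has a solution in $L^\infty_tL^2\cap L^2_tH_0^1$, and all the weighted norms above are finite for it. It satisfies \eqref{rbound} uniformly in $n$. By the usual local compactness argument, a subsequence converges to a solution $r$ of \eqref{eqr}. Then $U^a+r=U^\nu$ by uniqueness of finite energy solutions in two dimensions.

Finally, $U^\nu-ue_1=\delta Z+r$. By \eqref{Z} and \eqref{rbound}, this is $O(\nu^{1/2})$ in $L^2(\R^2_+)$. Since $Z$ is bounded, it is $O(\nu^{3/4})$ in $L^2((-\ell,\ell)\times(0,R\sqrt\nu))$. This proves \eqref{E} and completes the proof. \qed

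\appendix

\section{A technical lemma}

Write $\|f\|_*=\|f/(1+Y)\|_{L^2(\R_+)}$.

\begin{lemma}\label{lem:unique}
Let $f$ be bounded on $[0,T]\times[0,\infty)$, continuous outside the origin, and zero for $t=0$ and for $Y=0$. Suppose that
\[
\pa_tf+\pa_Y(Wf)-\pa_Y^2f=G
\]
in distributions, where $W|_{Y=0}=0$, $|\pa_YW|\le C$ and $\|G(t)\|_*\le C\|f(t)\|_*$. Then $f=0$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth compactly supported function with $\zeta=1$ near $0$. The function $\zeta(Y/R)f$ solves the heat equation with a source in $L^2_tH^{-1}$. The cut-off argument used for \eqref{weak} shows that it does so against all smooth test functions that vanish at $Y=0$, and with zero initial value. Such solutions are unique by duality. Hence $\zeta(Y/R)f\in C_tL^2\cap L^2_tH^1_0$.

With $\gamma=(1+Y)^{-2}\zeta(Y/R)^2$, we may therefore compute
\[
\frac d{dt}\int\gamma f^2+2\int\gamma(\pa_Yf)^2=\int f^2\big(\gamma''+W\gamma'-\gamma\,\pa_YW\big)+2\int\gamma fG\le C\|f\|_*^2,
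\]
uniformly in $R\ge1$. Integrate in time, let $R\to\infty$, and apply Gronwall's lemma.
\end{proof}

\section{Estimates for the Euler equations}

We use the localization theorem of Marchioro and Pulvirenti \cite{MP}, in the following form. Consider finitely many vorticity blobs in $\R^2$. Suppose that each has one sign and a fixed circulation, is bounded by $Kr^{-2}$, and is supported in a disc of radius $r$ about a fixed point. Suppose that the point vortex system issued from these points has no collision on $[0,T]$. Then for every $\eta>0$ and all sufficiently small $r$, each blob stays within distance $\eta$ of its point vortex on $[0,T]$.

\begin{proposition}\label{prop:euler}
There is $s_1=s_1(\Gamma,x_0,y_0)>0$ with the following property. For every $T\ge1$ and all sufficiently small $r$, the Euler solution in Theorem \ref{thm:pair} has $V$ and $\pa_xV$ continuous on $[0,T]\times\R$, and
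\[
\kappa\ge0,\qquad\int_0^1\kappa\,dt\ge\frac{s_1}2,\qquad\int_0^T\kappa\,dt\le9 .
\]
\end{proposition}

\begin{proof}
Extend the vorticity $\omega^e$ oddly in $y$, which gives four blobs in $\R^2$. The point vortex in the first quadrant moves according to
\[
\dot x_*=\frac\Gamma{4\pi}\frac{x_*^2}{y_*(x_*^2+y_*^2)},\qquad\dot y_*=-\frac\Gamma{4\pi}\frac{y_*^2}{x_*(x_*^2+y_*^2)} .
\]
The quantity $x_*^{-2}+y_*^{-2}$ is conserved, so there is no collision. For small $r$, the support of $\omega^e$ therefore stays away from the wall on $[0,T]$. The Biot--Savart law gives
\[
V(t,x)=\frac1\pi\int_{\R^2_+}\frac{y'\,\omega^e(t,x',y')}{(x-x')^2+y'^2}\,dx'dy',\qquad
\kappa(t)=\frac4\pi\int_{x,y>0}\frac{xy\,\omega^e}{(x^2+y^2)^2}\,dxdy\ge0 .
\]
In particular, $V$ and $\pa_xV$ are continuous. By the localization theorem, as $r\to0$ the function $\kappa$ converges uniformly on $[0,T]$ to
\[
\kappa_*=\frac{4\Gamma}\pi\frac{x_*y_*}{(x_*^2+y_*^2)^2}=-8\,\frac d{dt}\,\frac{y_*^2}{x_*^2+y_*^2}.
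\]
Hence $\int_0^T\kappa_*\,dt<8$. The proposition follows with $s_1=\int_0^1\kappa_*\,dt$.
\end{proof}

\end{document}
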